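\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\F}{\mathbb F_p}
\newcommand{\Diff}{\mathrm{Diff}_\partial}
\newcommand{\res}{\operatorname{res}}
\newcommand{\dd}{\mathrm d}
\newcommand{\G}{\bar\Gamma}

\title[Diffeomorphisms of discs]{Nonvanishing of the homotopy groups of diffeomorphisms of discs in a superlinear range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $\pi_k\Diff(D^d)\neq0$ for every $k\le c\,d^{5/3}$ when $d$ is large. More precisely, in every large dimension $N$ at least $\exp(cN^{1/5})$ homotopy spheres come from families of diffeomorphisms of a disc of dimension $O(N^{3/5})$. The main step uses a $4$-cell complex in an extended power to construct a new element of the $p$-primary stable stems. Its products with $\beta$-elements fill a positive proportion of the stems of size about $p^5$.
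\end{abstract}

\maketitle

\section{Introduction and main results}

Kervaire and Milnor \cite{KM} compared the group $\Theta_N$ of homotopy spheres with $\operatorname{coker}J_N$. The failure of $\Theta_N\to\operatorname{coker}J_N$ to be onto is the Kervaire invariant problem, which is now solved \cite{HHR,LWX}. A finer question asks how homotopy spheres arise from diffeomorphisms. A family of diffeomorphisms of $D^d$ fixing the boundary, parametrized by $S^k$, assembles to one diffeomorphism of $D^{d+k}$. Clutching gives the Gromoll map \cite{Gr}
$$\pi_k\Diff(D^d)\longrightarrow\Theta_N,\qquad N=d+k+1.$$
For fixed $N$ its image shrinks as $d$ decreases, and these images form the Gromoll filtration.

Antonelli, Burghelea and Kahn \cite{ABK} found nonzero elements with $d$ about $N/2$ in many odd dimensions. Burghelea and Lashof \cite{BL} found further torsion classes. For $N\equiv1,2\pmod 8$, Crowley, Schick and Steimle \cite{CS,CSS} went all the way down to $d=6$. These results concern special values of $N$. The same is true of the work on the case $k=0$ in even dimensions \cite{BHHM,BMQ,BBQ}, which is the subject of a conjecture of Wang and Xu \cite{WX}. Our result puts no congruence condition on $N$.

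\begin{thm}\label{main}
There are constants $c,C>0$ such that, for all sufficiently large $N$ and all $d$ with $CN^{3/5}\le d\le N-1$, the image of
$$\pi_{N-d-1}\Diff(D^d)\longrightarrow\Theta_N\longrightarrow\operatorname{coker}J_N$$
has order at least $\exp(cN^{1/5})$.
\end{thm}

\begin{cor}
There is $c'>0$ such that, for all sufficiently large $d$, we have $\pi_k\Diff(D^d)\ne0$ for every $k$ with $0\le k\le c'd^{5/3}$.
\end{cor}

The source of these classes is a family of products at a prime of size about $N^{1/5}$. Put $q=2p-2$ and $B=\beta_{p/p-1}$.

\begin{thm}\label{products}
There is an absolute constant $f\ge1$ with the following property. Put $\varepsilon=1/(4f+88)$. For every sufficiently large prime $p$ there is a $p$-primary element $Y$ in the stem $q(3p^3+3p^2-p+f)-4$ such that the products
$$\Pi=B^{m-1}\,Y^r\,\beta_{\ell p/p-1}\,\beta_{(t+1-\ell)p/p-a}\qquad\text{and}\qquad\alpha_1\Pi$$
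are nonzero in $\operatorname{coker}J$ whenever $1\le a,m,r\le\varepsilon p$ and $2\le t\le p^2/2$. Here $\ell=1$ if $p\nmid t$, and $\ell=2$ otherwise.
\end{thm}

There are about $p^5$ such products, in distinct stems of size about $p^5$. This density lets us reach a prescribed stem by choosing $p$. Because they are products, they also desuspend a long way.

\begin{cor}\label{origin}
For large $N$ and $n\ge CN^{2/5}$, the image of $\pi_{n+N}S^n$ in $\operatorname{coker}J_N$ has order at least $\exp(cN^{1/5})$.
\end{cor}

\begin{rem}
Our construction of $Y$ starts from an element of order $p$ and passes to a subcomplex of an extended power of a Moore spectrum. This goes back to Toda \cite{To68} and to the inductive approach to Kervaire classes of Barratt, Jones and Mahowald \cite{BJM}. Our complex has four cells, like the one through which Xu constructs $\theta_5$ \cite{Xu}. The class it produces is analogous to those of Mahowald \cite{Ma} and R.~Cohen \cite{Co}; see also \cite{HK}. The additional steps here are a division of this class by a large power of $v_1$ and the detection of long products. Composing in $PL(d)/O(d)$ is a method of \cite{BL,CS}. Controlling the digits of a fixed integer by varying the prime is familiar from \cite{GRa}.
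\end{rem}

\begin{rem}
We have not computed the constants. The method says nothing about fixed $d$ as $k\to\infty$. It is odd-primary, and it leaves open whether some $\theta_6$ has order $2$.
\end{rem}

Section 2 deduces the results above from four statements proved later. Section 3 constructs the class from which $Y$ is made. Section 4 proves the detection theorem, and Section 5 contains the remaining lemmas.

\section{The proof of the main theorem}

Throughout, $p$ is a sufficiently large prime and spectra are $p$-local. The letter $C$ denotes absolute constants. We use \cite{Rav} for standard facts on $BP$ and the Adams--Novikov spectral sequence. The \emph{degree} $|x|$ of an algebraic class is its internal degree divided by $q$, so $|v_i|=|t_i|=1+p+\dots+p^{i-1}$. We write $H^*$ for $\operatorname{Ext}_{BP_*BP}(BP_*,-)$, $\dd$ for the cobar differential, and
$$u=v_2^p,\qquad z=v_3^p,\qquad s=t_1^p,\qquad h_0=[t_1].$$
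By sparseness, no differential hits filtration $\sigma\le2p-2$ for the sphere or the Moore spectrum. A homotopy class of filtration at least $\sigma$ is therefore \emph{represented} by a well-defined element of $H^\sigma$, and it is nonzero if that element is.

Let $M$ be the mod $p$ Moore spectrum, with projection $\partial:M\to S^1$, Bockstein $\delta:M\to\Sigma M$ and Adams map $\alpha$. We also write $\delta$ for the Bockstein derivation of $H^*(BP_*/p)$. There are classes $\omega_{t,a}\in\pi_*M$ represented by the cocycles
$$\dd(u^t)/v_1^{p-a}\equiv t\,v_1^au^{t-1}t_1^{p^2}\pmod{v_1^p}.$$
They exist for $t\ge1$ and $1\le a\le p-1$ \cite{Ok1,Za}, and for $t\ge2$ and $a=0$ \cite{Ok2}. We have $\beta_{tp/p-a}=\partial\omega_{t,a}$.

We detect classes in the Hopf algebroid
$$A=\F[v_1,\dots,v_4]/(v_1^p),\qquad\G=A[t_1,\dots,t_4]/(t_1^{p^2},t_2^p,t_3^p,t_4^p),$$
which is discussed in Section 4. In degrees at most $p^4$ there is a multiplicative map $\res:H^*(BP_*/p)\to H^*(\G)$. The element $s$ is primitive in $\G$, and we put
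$$b=\Big[\sum_{0<i<p}\tfrac1p\tbinom pi\,s^i\otimes s^{p-i}\Big]\in H^2(\G).$$
Define the \emph{weight} of a monomial of $A$ by
$$w(v_1^iv_2^jv_3^kv_4^l)=pi+\lfloor j/p\rfloor-l.$$
The weight of an element is the least weight of its monomials, and $w(0)=\infty$.

\begin{thm}\label{X}
There are an absolute constant $L$, a cocycle $\omega_0\in BP_*BP/p$ of degree $3p^3+2p^2-p+1$, and a class $X\in\pi_*M$ represented by $v_1^{L+5}(v_1\delta\omega_0+\lambda h_0\omega_0)$ for some $\lambda\in\F$. Moreover
$$\omega_0\equiv3u^{3p-1}t_1+g_1t_1^{p^2}+g_2t_2^{p^2}\pmod{v_1^p},\qquad g_1\equiv3u^{3p-2}v_2\pmod{v_1}.$$
\end{thm}

\begin{lem}\label{bock}
Let $x\in BP_*BP/p$ be a cocycle of degree at most $p^4$ with
$$x\equiv\lambda u^kt_1+g_1t_1^{p^2}+g_2t_2^{p^2}\pmod{v_1^p},\qquad\lambda\in\F.$$
Let $\xi\in A$ be the image of $g_1$ under the counit. Then $\xi$ is invariant, $\res x=\lambda u^kh_0$, and $\res\delta x=\pm\xi b+\lambda\eta h_0$ for some $\eta\in H^1(\G)$.
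\end{lem}

\begin{thm}\label{detect}
Let $\xi\in A$ be invariant of degree at most $\frac34p^4$, and let $0\le n\le p$. Suppose that $b^{n+1}\xi h_0=0$, or that $b^n(\xi b+\eta h_0)=0$ for some $\eta\in H^1(\G)$. Then $w(v_1^{6n+C}\xi)\ge p^2-Cp$.
\end{thm}

\begin{lem}\label{primes}
For large $N$, put $P=(2N)^{1/5}$. For at least $cP/\log P$ primes $p\in[P,2^{1/5}P]$, the integer $N$ is the stem of one of the elements $\Pi$ or $\alpha_1\Pi$ of Theorem \ref{products} with $m\ge5$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{products}]
Put $f=L+8$ and $Y=\partial(\omega_{1,1}X)$. By the geometric boundary theorem \cite[2.3.4]{Rav}, $Y$ has filtration at least $4$, and its reduction mod $p$ is represented by $\delta(\omega_{1,1}X)$. Lemma \ref{bock} gives
$$\res\omega_{t,a}=0,\qquad\res\delta\omega_{t,a}=\pm t\,v_1^au^{t-1}b,\qquad\res X=\pm v_1^{L+6}(\xi_0b+\eta h_0),$$
where $\xi_0$ is invariant and $\xi_0\equiv3u^{3p-2}v_2\pmod{v_1}$. So the reduction of $Y$ restricts to $\pm v_1^{f-1}b(\xi_0b+\eta h_0)$.

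The product $\Pi$ has filtration at least $2m+4r+2$, which is less than $2p-2$. Its degree is
\begin{equation}\label{deg}
D=m(p^2+1)+r(3p^3+3p^2-p+f)+t(p^2+p)-p+a<\tfrac34p^4 .
\end{equation}
Since $h_0^2=0$, its reduction restricts to a unit times
$$b^{m+2r}(\xi b+\eta'h_0),\qquad\xi=v_1^{a+m+(f-1)r}u^{t-1}\xi_0^r,$$
for some $\eta'$. The reduction of $\alpha_1\Pi$ restricts to a unit times $b^{m+2r+1}\xi h_0$.

Put $n=m+2r$. The element $v_1^{6n+C}\xi$ contains the monomial $v_1^iv_2^ru^{t-1+(3p-2)r}$, where $i\le(f+19)\varepsilon p+C<p$. This monomial has weight at most
$$(f+22)\varepsilon p^2+\tfrac12p^2+Cp=\tfrac34p^2+Cp.$$
By Theorem \ref{detect}, both restrictions are nonzero. Hence $\Pi$ and $\alpha_1\Pi$ are nonzero. They are not in the image of $J$, which is detected in filtration one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{origin}]
Let $p$ be one of the primes of Lemma \ref{primes}. Write the resulting element of the $N$-stem as $B\cdot y$, and let $\mu=q(p^2+1)-2$ be the stem of $B$.

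At $p$, the map $\pi_{n+k}S^n\to\pi_k^s$ is onto for $k<n(p-1)-2$. We use this to desuspend $y$ to $\tilde y:S^N\to S^\mu$, one factor at a time. Three factors $B$ give a map $S^{4\mu}\to S^\mu$. The stem of $Y$ is about $6p^4$ and $4\mu(p-1)$ is about $8p^4$, so $Y$ desuspends to $S^{4\mu}$. The source then has dimension greater than $5p^4$. Every remaining factor has stem less than $2p^5$, so it desuspends as well.

Regard $B$ as an element of $\pi_\mu G$. The group $\pi_\mu(G/PL)$ has no odd torsion, so the image of $B$ in $\pi_\mu(G/O)$ lifts to $\pi_\mu(PL/O)=\Theta_\mu$. Morlet's equivalence identifies $\pi_k\Diff(D^d)$ with $\pi_{d+k+1}(PL(d)/O(d))$. It takes the Gromoll map to stabilization \cite{BL,CS}. Since $\pi_0\Diff(D^{\mu-1})\to\Theta_\mu$ is onto, $B$ lifts to
$$\tilde B:S^\mu\to PL(d)/O(d)\qquad\text{for every }d\ge\mu-1.$$
The image of $\tilde B\circ\tilde y$ in $\pi_N(G/O)$ is that of $\pm By$. So the image in Theorem \ref{main} has order divisible by $p$. We have $\mu\le CN^{3/5}$, and the product of the primes in Lemma \ref{primes} is at least $\exp(cN^{1/5})$. This proves Theorem \ref{main}.

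Finally, $B$ itself desuspends to $S^n$ for $n\ge2p^2+3$. Composing with a suspension of $\tilde y$ proves Corollary \ref{origin}.
\end{proof}

\section{A $4$-cell complex and the class $X$}

Let $\omega=\omega_{3,0}\in\pi_nM$, where $n=q(3p^2+2p)-1$. Let $F\in H^1(BP_*/p)$ be the class of the $p$-th power of a cocycle representing $\omega$. It has degree $D_0=3p^3+2p^2$. We first divide $F$ by a power of $v_1$, and then imitate this division in homotopy.

\begin{lem}\label{divide}
Modulo $v_1$, the class $\omega$ is represented by $3v_2^{3p-1}t_1$, and $F$ by $3u^{3p-1}t_1^p$. There is a cocycle $\omega_0$ of the form stated in Theorem \ref{X} with $v_1F=v_1^p[\omega_0]$.
\end{lem}

\begin{proof}
Modulo $p$ we have $\dd v_2=v_1t_1^p-v_1^pt_1$ and
$$\dd v_3\equiv v_2t_1^{p^2}-v_2^pt_1+v_1t_2^p\pmod{v_1^2}.$$
Subtracting $3\,\dd(v_2^{2p-1}v_3)$ from $\dd(u^3)/v_1^p$ gives the representative $3v_2^{3p-1}t_1+v_1g$, with $g\in(v_1,t_1^p,t_2^p)$. So $F$ is represented by $3u^{3p-1}t_1^p+v_1^pg^p$. Multiply this by $v_1$ and subtract $3\,\dd(u^{3p-1}v_2)$. The result is $v_1^p\omega_0$, where
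$$\omega_0\equiv3u^{3p-1}t_1+3u^{3p-2}\eta_R(v_2)\,t_1^{p^2}+v_1g^p\pmod{v_1^p}.$$
The cobar complex has no $v_1$-torsion, so $\omega_0$ is a cocycle.
\end{proof}

Let $M'=\Sigma^{n-1}M$, and let $\omega':M'\to S$ be dual to $\omega$. We write $D_p$ for the extended power.

\begin{prop}\label{psi}
There are a $4$-cell complex $W$ of dimension $pn+p-1$ and maps
$$\Sigma^{\nu-1}M\xrightarrow{\ g\ }W\longrightarrow D_pM'\xrightarrow{D_p\omega'}D_pS\longrightarrow S,\qquad\nu=p(n+1)+q-2,$$
whose composite is dual to a class $\Psi\in\pi_\nu M$ represented by a unit times $v_1\delta F+\lambda'h_0F$, for some $\lambda'\in\F$.
\end{prop}

\begin{proof}
Let $\iota\in H_{n-1}M'$ and $\tau\in H_nM'$ be generators, and write $Q=Q^{(n+1)/2}$. In dimensions at most $pn+p-1$, the homology of $D_pM'$ consists of three Bockstein pairs \cite{CLM}. Their heights above the bottom dimension $p(n-1)$ are as follows:
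$$(\iota^p,\iota^{p-1}\tau):\ 0,\,1;\qquad(\beta Q\iota,Q\iota):\ q-1,\,q;\qquad(\beta Q\tau,Q\tau):\ q,\,q+1.$$
Take a homology decomposition by Moore spectra. The attaching map of the third pair projects to a homologically trivial self-map of the second, and such a map is null. So the first and third pairs form a complex $W\to D_pM'$. Up to suspension, $W$ is the cofiber of a map $\kappa:\Sigma^{q-1}M\to M$.

The group of such maps has basis $\delta\alpha,\alpha\delta$, and $\alpha^2\delta+\delta\alpha^2=2\alpha\delta\alpha$ \cite{To71}. The Nishida relations give $P^1_*Q\tau=0$, so $\kappa$ is a multiple of $\delta\alpha$. Put $\theta=2\delta\alpha-\alpha\delta$. Then $\kappa\theta=0$, so $\theta$, as a map to the top Moore spectrum of $W$, lifts to $g:\Sigma^{\nu-1}M\to W$.

Let $\phi:W\to S$ be the composite in the statement. We view it as an element of $\pi_0DW$. Let $e$ be the inclusion of the bottom Moore spectrum of $DW$. We claim that $\phi$ is represented by a unit times $e_*F$.

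We compute with the $E_\infty$ ring $MU$, which gives the same $E_2$-term. Choose a null-homotopy of $\omega'$ in $MU$. Its two images in $MU\wedge MU$ differ by a cocycle $\Sigma M'\to MU\wedge MU$. Since $n$ is odd, this factors through a map $x:S^{n+1}\to MU\wedge MU$ on the top cell, and $x$ represents $\omega$ mod $p$. Applying $D_p$ to the null-homotopy shows that $\phi$ is represented by the cocycle
$$\Sigma W\to\Sigma D_pS^n\to D_pS^{n+1}\xrightarrow{D_px}D_p(MU\wedge MU)\to MU\wedge MU.$$
The complex $\Sigma W$ has dimension $p(n+1)$, so it maps to the bottom cell of $D_pS^{n+1}$. The degree on its top cell is a unit, because the suspension of $Q\tau$ is a unit times the $p$-th power of the suspension of $\tau$. The cocycle is therefore a unit times $x^p$ on the top cell of $\Sigma W$. This proves the claim.

The map $Dg$ is zero on $BP$-homology by parity. By the geometric boundary theorem, $\Psi=Dg\circ\phi$ is represented by the image of $e_*F$ under the associated connecting homomorphism. We have $Dg\circ e=D\theta=\pm(2\alpha\delta-\delta\alpha)$. So, up to a unit, this image is $2v_1\delta F-\delta(v_1F)$, which has the stated form.
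\end{proof}

Put $j=p-2$.

\begin{prop}\label{divisible}
There is an absolute constant $L$ such that $\alpha^{L+4}\Psi$ is divisible by $\alpha^j$ in $\pi_*M$.
\end{prop}

\begin{proof}
Let $R$ be the cofiber of $\beta_1^6$. It is an $E_5$-ring by \cite[Theorem 1.4]{Bu}. Let $V=M/\alpha$, with reduction map $\rho:M\to V$. By Lemma \ref{divide}, $\rho\omega$ has the same representative as $\alpha_1v$, where $v\in\pi_*V$ is a multiple of Smith's class $v_2^{3p-1}$ \cite{Sm}. The difference has filtration at least $2p-1$. By Lemma \ref{beta} below, it is divisible by $\beta_1^6$.

Hence the image of $\omega$ in $\pi_n(M\wedge R)$ lifts to $Z\wedge R$, where $Z$ is the fiber of
$$(\rho,-\alpha_1):M\vee\Sigma^{q-1}V\longrightarrow V.$$
The spectrum $Z$ is an extension of $\Sigma^qM$ and $\Sigma^{q-1}V$, so its cells lie in dimensions $q-1$ to $2q+1$. Dually, $M'\to S\to R$ factors through $Z'=\Sigma^nDZ$.

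Write $D_{5,p}$ for the extended power formed with the space of configurations of $p$ points in $\mathbb R^5$. By Lemma \ref{conf} below, $W\to D_pM'$ lifts to $D_{5,p}M'$. So the image of $\Psi$ in $\pi_\nu(R\wedge M)$ comes from a class
$$\gamma\in\pi_\nu(T\wedge M),\qquad T=D_{5,p}Z'.$$
The cells of $T$ have dimensions $k$ between $p(n-2q-1)$ and $p(n-q+1)+4(p-1)$. For these,
$$(p-1)q-2\le\nu-k\le(2p+2)q.$$

Let $K=M/\alpha^j$, with the self-map $\alpha_K$ induced by $\alpha$. Below dimension $3pq$, the cokernel of $J$ is nonzero in a bounded number of stems \cite[4.4.20]{Rav}. Outside a bounded set of dimensions in this range, $\pi_*M$ is therefore spanned by the $\alpha$-towers on $1$ and $\alpha_1$. So there is an absolute bound $L$ for the number of $i$ with $jq<i<3pq$ and $\pi_iK\ne0$.

Let $\gamma_l$ be the image of $\alpha^l\gamma$ in $\pi_*(T\wedge K)$. If $\gamma_l\ne0$, let $k_l$ be the least $k$ such that $\gamma_l$ comes from the $k$-skeleton of $T$. Then $\pi_{\nu+lq-k_l}K\ne0$. Since $\gamma_{l+1}=\alpha_K\gamma_l$, we have $k_{l+1}\le k_l$. Thus the numbers $\nu+lq-k_l$ increase strictly, and for $l\le L$ they lie between $jq$ and $3pq$. It follows that $\gamma_L=0$.

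So the image of $\alpha^L\Psi$ in $\pi_*K$ dies in $R\wedge K$, which means that it is divisible by $\beta_1^6$. We have $\alpha^2\beta_1=0$ on $M$ \cite{To71}, and hence $\alpha_K^4\beta_1^2=0$ on $K$. Therefore $\alpha^{L+4}\Psi$ maps to zero in $\pi_*K$.
\end{proof}

The quotient is determined on the $E_2$-page by the next lemma.

\begin{lem}\label{inj}
Multiplication by $v_1^j$ is injective on $H^2(BP_*/p)$ in degree $D_0-p+L+7$.
\end{lem}

\begin{proof}
The kernel is the image of $H^1(BP_*/(p,v_1^j))$ in degree $D_0+L+5$. We show that every class in this group lifts to $H^1(BP_*/p)$. Its leading term in the $v_1$-adic filtration lies in $H^1(BP_*/(p,v_1))$, in a degree in the interval
$$I=[D_0-p+2,\ D_0+p-3].$$

By \cite[Theorem 5.10]{MRW}, the $v_2$-torsion in $H^1(BP_*/(p,v_1))$ of positive degree lies in degrees
$$ep^i(p^2+p+1)-a(p+1),\qquad e\ge1,\quad1\le a\le a_i,$$
where $a_0=1$, $a_1=p$ and $a_i<2p^i$. None of these lies in $I$. For $i=0$ the nearest are $D_0-p^2-3$ and $D_0+p-2$. For $i=1$ they are below $D_0-p$ or at least $D_0+2p$. For $i\ge2$ they exceed $D_0+p$.

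After inverting $v_2$, the group is free over $\F[v_2^{\pm1}]$ on $h_0$, $h_1=[t_1^p]$ and a class $\zeta$ of degree $0$ \cite{MRW}. Put $k=3p^2-p+1$. The only possible leading terms are then multiples of
$$v_2^{k-1}h_1,\qquad v_2^k\zeta,\qquad v_2^kh_0,$$
in degrees $D_0$, $D_0+1$ and $D_0+2$.

The last two do not lift modulo $v_1^3$, even after inverting $v_2$; compare \cite{Sh}. Indeed, $u$ is then an invariant unit, so we may take $k=1$. The $v_1$-Bockstein of $v_2\zeta$ is $h_1\zeta$. The cochain $v_2t_1+v_1(t_1^{p+1}-t_2)$ has coboundary $\pm v_1^2b_{1,0}$, where $b_{1,0}$ represents $\beta_1$. The classes $h_1\zeta$ and $b_{1,0}$ are linearly independent \cite[\S6.3]{Rav}.

So the leading term is a multiple of the reduction of $F$. After subtracting a multiple of $v_1^{L+5}F$, no possible leading term remains.
\end{proof}

\begin{proof}[Proof of Theorem \ref{X}]
Choose $X$ with $\alpha^jX=\alpha^{L+4}\Psi$. By sparseness, $X$ has filtration at least $2$. Since $v_1F=v_1^p\omega_0$ and $\delta(v_1^p)=0$, Proposition \ref{psi} shows that $\alpha\Psi$ is represented by a unit times $v_1^p(v_1\delta\omega_0+\lambda h_0\omega_0)$ for some $\lambda$. Cancel $v_1^j$ by Lemma \ref{inj}, and rescale $X$.
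\end{proof}

\section{Detecting products}

We use the formulas
\begin{equation}\label{fgl}
{\sum}^F\Delta(t_i)={\sum}^Ft_i\otimes t_j^{p^i},\qquad{\sum}^Ft_i\,\eta_R(v_j)^{p^i}\equiv{\sum}^Fv_i\,t_j^{p^i}\pmod p.
\end{equation}
Modulo $(p,v_1)$, the formal group law is additive below degree $p^2$. So for $i\ge2$, the coproduct $\Delta(t_i)$ lies in the ideal generated by $v_1$ and by $t_1^p,t_2,t_3,\dots$ in the two factors. Taking $p$-th powers shows that $\G$ is a quotient Hopf algebroid of the one generated by $v_i,t_i$ for $i\le4$. In degrees at most $p^4$ the remaining generators do not occur, which defines $\res$.

All degrees below are at most $p^4$. In particular $v_4$ has exponent less than $p$, and every element of $A$ has weight greater than $-p$. In $\G$, the second formula in \eqref{fgl} gives
\begin{equation}\label{eta}
\begin{aligned}
\eta_R(v_2)&=v_2+v_1s,\\
\eta_R(v_3)&=v_3-ut_1-v_1\textstyle\sum_{0<i<p}\frac1p\binom pi v_2^{p-i}(v_1s)^i,\\
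\eta_R(v_4)&=v_4-(z-u^ps)t_1-u^pt_2+(\text{a polynomial in }v_1,v_2,v_3,v_1s,ut_1).
\end{aligned}
\end{equation}
Thus $u$ is invariant and $\eta_R(z)=z-u^ps$.

On a right $\G$-comodule, let $x_i$ be the operator given by the coefficient of $t_i$ in the coaction, and let $y$ be the coefficient of $s$. They lie in the dual algebra $\mathcal R$ of $\G$. The monomials
$$x^Iy^i=x_1^{I_1}\cdots x_4^{I_4}y^i,\qquad0\le I_k,i<p,$$
form a left $A$-basis of $\mathcal R$. This holds modulo $(v_1,\dots,v_4)$, where the $x_k$ generate a normal Hopf subalgebra with quotient $\F[y]/(y^p)$, and it lifts by the graded Nakayama lemma.

If we give $t_1$ weight $-1$ and $t_2$ weight $-p$, then \eqref{eta} shows that $\eta_R$ does not lower weight. Hence on $A$ the operators $x_2$ and $y$ raise weight by at least $p$, and no operator dual to a monomial in the $t_i$ lowers it.

Put $\Gamma_1=\G/(s)$.

\begin{lem}\label{kernel}
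The $x_i$ commute, and $x_i^p=c_iv_1x_{i+1}$ with $c_i\in\F^\times$ for $i\le3$. The element $v_1^3$ annihilates $H^i(\Gamma_1)$ for $i\ge2$.
\end{lem}

\begin{proof}
In $\Gamma_1$, the right side of the first formula in \eqref{fgl} reduces to the formal sum of the eight elements $t_i\otimes1$ and $1\otimes t_i$, all with $p$-th power zero. Only terms of the group law of degree less than $p^2$ contribute, and these involve only $v_1$. So $\Gamma_1=A\otimes_k\Lambda$, where $k=\F[v_1]/(v_1^p)$ and $\Lambda=k[t_1,\dots,t_4]/(t_i^p)$ is a cocommutative Hopf algebra.

The dual of $\Lambda$ is the restricted enveloping algebra on the $x_i$. For degree reasons $x_i^p$ is a multiple of $v_1x_{i+1}$. The multiple is nonzero because of the degree $p$ term of the group law.

The relation $x_4^p=0$ has degree greater than $p^4$. So in our range $H^*(\Gamma_1)=\operatorname{Ext}_{E}(k,A)$, where $E$ is the reduction modulo $v_1^p$ of
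$$\tilde E=\F[v_1][x_1,\dots,x_4]/(x_i^p-c_iv_1x_{i+1}:i\le3).$$
The ring $\tilde E$ is free over $\F[v_1]$, and it becomes polynomial on $x_1$ when $v_1$ is inverted. Its augmentation ideal $\mathfrak a$ satisfies $v_1^3\mathfrak a\subset x_1\tilde E\cong\tilde E$. So multiplication by $v_1^3$ on $\mathfrak a$ factors through a free module. This persists modulo $v_1^p$, and the last assertion follows.
\end{proof}

We will use two consequences for a monomial $x^I$.
\begin{enumerate}
\item[(a)] If $I_3=I_4=0$ and $x^I$ has degree at least $pl$, then $I_2\ge l-1$.
\item[(b)] If $I_3+I_4>0$, then $v_1^2x^I$ is $x_2^p$ times a polynomial in $v_1$ and the $x_k$.
\end{enumerate}

Let $U=A[s]/(s^p)\subset\G$. Change of rings gives $H^*(\G;U)=H^*(\Gamma_1)$. Let $\tau:U\to A$ be the coefficient of $s^{p-1}$. Up to a unit, multiplication by $b$ is the composite of the two connecting maps of the exact sequence
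$$0\to A\to U\xrightarrow{\partial/\partial s}U\xrightarrow{\ \tau\ }A\to0.$$
Lemma \ref{kernel} therefore gives the following.

\begin{lem}\label{cancel}
Let $x\in H^i(\G)$ satisfy $bx=0$. If $i\ge1$, then $v_1^3x$ lifts along $\tau$ to $H^i(\G;U)$. If $i\ge2$, then $v_1^6x=0$.
\end{lem}

Applying this $n$ times reduces Theorem \ref{detect} to the next two propositions.

\begin{prop}
If $\xi$ is invariant and $\xi b+\eta h_0=0$, then $w(v_1^2\xi)\ge p^2-6p$.
\end{prop}

\begin{proof}
Let $N_1=A\cdot1\oplus Ae_1$ be the extension classified by $\eta$. Glue it to $U$ along $A\cdot1$. The hypothesis says that we can adjoin a further generator $e$, with coaction
$$e\mapsto e\otimes1\pm e_1\otimes t_1+\xi\sum_{0<i<p}\tfrac1p\tbinom pi\,s^i\otimes s^{p-i}+1\otimes\varphi$$
for a suitable $\varphi\in\G$.

Filter $N_1$ by $w(ge_1)=w(g)$ and $w(g\cdot1)=w(g)+2p$. All coefficients have weight greater than $-p$. So $x_2$ and $y$ still raise weight by at least $p$ on $N_1$, and the other $x_k$ do not lower it. Each $x_ke$ lies in $N_1$ and has weight at least $-p$. Since $\xi$ is invariant, for $1\le i\le p$ we have
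$$y^ie=(p-1)(p-2)\cdots(p-i+1)\,\xi s^{p-i}+n_i,\qquad n_i\in N_1,\quad w(n_i)\ge(i-2)p.$$
In particular $y^pe=-\xi\cdot1+n_p$.

Now expand $y^p$ in the basis $x^Iy^i$. Only monomials of degree at least $p^2$ occur, so $I\ne0$, and $x^I$ annihilates $\xi s^{p-i}$. If $I_3=I_4=0$, then $i+I_2\ge p-1$ by (a), so $x^Iy^ie$ has weight at least $(p-3)p$. Otherwise (b) shows that $v_1^2x^Iy^ie$ has weight at least $(p-2)p$. The coefficients in $A$ lower weight by less than $p$. Hence $v_1^2\xi\cdot1$ has weight at least $(p-4)p$ in $N_1$, as required.
\end{proof}

\begin{prop}
If $\xi$ is invariant and $\xi h_0$ lifts along $\tau$ to $H^1(\G;U)$, then $w(v_1^4\xi)\ge p^2-Cp$.
\end{prop}

\begin{proof}
Let $U\oplus Ae$ be the extension given by the lift. Let $\epsilon:U\to A$ be the constant coefficient, which commutes with the $x_k$. The map $n\mapsto(\epsilon y^in)_{0\le i<p}$ is a bijection $U\to A^p$. So after changing $e$ by an element of $U$, we may assume that $\epsilon(y^ie)=0$ for $0<i<p$. There is then $g\in A$ with
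$$\tau(x_1e)=\xi+x_1g,\qquad\tau(x_2e)=x_2g,\qquad\tau(ye)=yg.$$

Let $\varrho$ be a product of the operators $x_k$ and $y$, of positive degree at least $pl$, where $l\le p$. Expand it in the basis $x^Iy^i$. Only terms with $i=0$ contribute to $\epsilon(\varrho e)$. By (a) and (b), $v_1^2\epsilon(\varrho e)$ has weight at least $(l-4)p$.

On $U$, the operator $y$ is the sum of $\partial/\partial s$ and its action on coefficients. It follows that
$$\tau=-\epsilon(\partial/\partial s)^{p-1}=-\sum_{l=0}^{p-1}y^l\,\epsilon\,y^{p-1-l}.$$
So $v_1^2\tau(\varrho e)$ has weight at least $(p-5)p$ for $\varrho=x_1,x_2,y$. Replace $\xi$ and $g$ by $v_1^2\xi$ and $v_1^2g$, and write $\equiv$ for congruence modulo weight $p^2-Cp$. We obtain
$$x_1g\equiv-\xi,\qquad x_2g\equiv0,\qquad yg\equiv0.$$

By \eqref{eta}, $x_2=-u^p\,\partial/\partial v_4$, and $x_1=-u\,\partial/\partial v_3$ on elements not involving $v_4$. Thus the invariant $\xi$ lies in $A_0=\F[v_1,v_2,z]/(v_1^p)$. Comparing monomials, we also get $g\equiv g_0+g_1v_3$ with $g_0,g_1\in A_0$ and $ug_1\equiv\xi$.

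On $A_0$, the operator $y$ is the derivation $\mathcal D=v_1\,\partial/\partial v_2-u^p\,\partial/\partial z$. Moreover
$$y(g_0+g_1v_3)=\mathcal Dg_0-v_1^2v_2^{p-1}g_1+(\mathcal Dg_1)v_3.$$
Therefore $\mathcal D(ug_0)\equiv v_1^2v_2^{p-1}\xi$.

Lift this congruence to the polynomial ring $\F[v_1,v_2,z]$, where multiples of $v_1^p$ have weight at least $p^2$. There $\mathcal D$ raises weight by at least $p$, we have $\mathcal D^p=0$, and $\mathcal D\xi$ has weight at least $p^2$. Applying $\mathcal D^{p-1}$ shows that $v_1^{p-1}\cdot v_1^2\xi$ has weight at least $p^2-Cp+p(p-1)$. Dividing by $v_1^{p-1}$ completes the proof.
\end{proof}

\section{A few proofs}

We begin with the two lemmas used in Proposition \ref{divisible}.

\begin{lem}\label{beta}
Every element of $\pi_iV$ with $i<4p^2q$ and filtration at least $2p-1$ is divisible by $\beta_1^6$.
\end{lem}

\begin{proof}
Let $T_0=S^0\cup e^q\cup\dots\cup e^{(p-1)q}$ be the complex whose $BP$-homology has basis $1,t_1,\dots,t_1^{p-1}$. Put $\bar T_0=T_0/S^0$. There are cofiber sequences
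$$\Sigma^{-1}\bar T_0\to S^0\to T_0,\qquad S^{pq-2}\to\Sigma^{-1}\bar T_0\to\Sigma^{q-1}T_0,$$
whose first maps compose to a unit times $\beta_1$ \cite[\S7.1]{Rav}.

The algebraic Novikov and May spectral sequences bound $H^*(BP_*(T_0\wedge V))$ by
$$\F[v_2,v_3,\dots]\otimes E(h_{k,l})\otimes\F[b_{k,l}],\qquad(k,l)\ne(1,0).$$
Only five of the $h_{k,l}$ lie in stems below $5p^2q$, and each $b_{k,l}$ has stem at least $p^2q-2$. So in these stems the $E_2$-term for $T_0\wedge V$ vanishes above an absolute filtration $\sigma_0$.

Let $I$ be the fiber of $S\to BP$. For $\sigma\ge\sigma_0$, the map $I^{\wedge(\sigma+1)}\to I^{\wedge\sigma}$ is then zero on homotopy groups in this range after smashing with $T_0\wedge V$. Apply this to each cofiber sequence in turn. An element of filtration $\sigma+2$ is $\beta_1$ times an element of filtration at least $\sigma$. For large $p$ we can repeat this six times.
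\end{proof}

\begin{lem}\label{conf}
The map $W\to D_pM'$ lifts to $D_{5,p}M'$.
\end{lem}

\begin{proof}
Let $E^{(r)}$ be the $r$-skeleton of $E\Sigma_p$, and let $\mathcal C$ be the ordered configuration space of $p$ points in $\mathbb R^5$. By cellular approximation, $W$ maps to $E^{(2p)}_+\wedge_{\Sigma_p}M'^{\wedge p}$. It suffices to lift $E^{(2p)}_+\to S^0$ to $\mathcal C_+$, stably and Borel equivariantly.

The homology of $\mathcal C$ is concentrated in degrees $4i$ with $0\le i\le p-1$. In degree $4i$ it is a sum indexed by the partitions of $\{1,\dots,p\}$ into $p-i$ blocks \cite{CLM}. For $0<i<p-1$, the stabilizer of such a partition has order prime to $p$. So these homology groups are projective over $\mathbb Z_{(p)}[\Sigma_p]$.

Let $Q_0$ be the cofiber of $\mathcal C_+\to S^0$. Killing these groups one at a time gives cofiber sequences $P_i\to Q_{i-1}\to Q_i$ for $1\le i\le p-2$. Each $P_i$ is a retract of a wedge of free $\Sigma_p$-spheres of positive dimension, and $Q_{p-2}$ is $4(p-1)$-connected. In particular $E_+^{(4p-4)}\to Q_{p-2}$ is null.

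Any map $E^{(r+1)}_+\to P_i$ is null on $E^{(r)}_+$, because $E^{(r)}\to E^{(r+1)}$ is nonequivariantly null. By downward induction on $i$, the map $E^{(3p-2)}_+\to Q_0$ is null.
\end{proof}

Next we prove the two lemmas of Section 2.

\begin{proof}[Proof of Lemma \ref{bock}]
The formula for $\res x$ is immediate. Let $\mathfrak j$ be the ideal of the cobar $2$-cochains generated by $t_1^{p^2},t_2^p,t_3^p,t_4^p$ in both factors.

Modulo $(p,v_1^p)$, the cochain $u^kt_1$ is a cocycle, $t_1^{p^2}$ is primitive, and $\dd(g_2t_2^{p^2})\in\mathfrak j^2$. So the equation $\dd x=0$ modulo $\mathfrak j^2$ gives
$$\Delta g_1=g_1\otimes1=1\otimes g_1\qquad\text{in }\G\otimes_A\G.$$
Applying counits shows that $g_1=\xi$ in $\G$ and that $\xi$ is invariant.

Lift $x$ integrally, and compute its coboundary modulo $(p^2,v_1^p,\mathfrak j)$. This quotient is free over $\mathbb Z/p^2$.
\begin{itemize}
\item Multiples of $v_1^p$ contribute nothing, since $\eta_R(v_1^p)\equiv v_1^p\pmod{p^2}$.
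\item Multiples of $p$ contribute $p$ times a coboundary.
\item The element $\Delta(t_2^p)$ is divisible by $p$ in the quotient, so $\Delta(t_2^{p^2})=0$.
\item We have $\Delta(t_1^{p^2})=pb$.
\item We have $\eta_R(u^k)-u^k=p\eta$ for some $\eta\in\G$.
\end{itemize}
Thus $\res\delta x$ is represented by $\pm\xi b+\lambda\eta\otimes t_1$. This cochain and $\xi b$ are both cocycles, so $\lambda\eta$ is one too.
\end{proof}

\begin{proof}[Proof of Lemma \ref{primes}]
Put $n=\lceil N/2\rceil$, and let $\kappa\in\{0,1\}$ be the parity of $N$. With $D$ as in \eqref{deg}, we must solve
$$n=(p-1)(D+\kappa)-(m+2r+1).$$
Let $\sigma$ be the least positive residue of $-n$ modulo $p-1$, and put $D=(n+\sigma)/(p-1)-\kappa$. Let $\rho_0$ and $\rho_1$ be the least nonnegative residues of $D$ modulo $p$ and modulo $p+1$. The system
$$m+2r+1=\sigma,\qquad a+m+fr=\rho_0,\qquad a+2m+(f+1)r+1=\rho_1$$
is unimodular, so it has an integer solution $(a,m,r)$. Equation \eqref{deg} then holds modulo $p(p+1)$, and it determines an integer $t$. If $1\le a,m,r\le\varepsilon p$, then $t/p^2=n/p^5-3r/p+O(1/p)$. Since $n/p^5\in[\frac18,\frac14]$ up to a negligible error, we get $2\le t\le p^2/2$.

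It remains to arrange that $(a,m,r)/p\in(\varepsilon/2,\varepsilon)^3$. Modulo $\mathbb Z^3$, the point $(\sigma,\rho_0,\rho_1)/p$ is within $O(1/p)$ of
\begin{equation}\label{point}
\Big(\frac{-n}{p-1},\ \frac n{p(p-1)},\ \frac n{p^2-1}\Big).
\end{equation}
So our condition holds when \eqref{point} lies in a fixed nonempty open subset of the torus. We show that these points become equidistributed as $p$ runs through the primes in $[P,2^{1/5}P]$.

A fixed nonzero integer combination of the coordinates is $nR(p)$, where $R$ is a nonzero rational function with $R(x)\sim\text{const}\cdot x^{-i}$ for some $i\in\{1,2,3\}$. By Weyl's criterion it suffices to prove
$$\sum_{P<l\le2^{1/5}P}\Lambda(l)\,e^{2\pi\sqrt{-1}\,nR(l)}=o(P).$$
Put $H=nP^{-i}$, so that $P^2\ll H\ll P^4$.

We use van der Corput's estimate \cite[Theorem 2.9]{GK}. Suppose that a phase on a subinterval of $[K,2K]$ has $k$-th derivative of order $H'K^{-k}$ for $1\le k\le14$, where $K\ll H'\ll K^{12}$. Then its exponential sum is $O(K^{1-c})$.

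Vaughan's identity \cite[\S13.4]{IK} reduces our sum, up to factors $P^{o(1)}$, to sums of two kinds. The first kind has phase $x\mapsto nR(lx)$ with $l\le P^{1/3}$. The estimate applies with $H'=H$.

The second kind is a bilinear sum over $l\asymp K'$ and $x\asymp K$, where $KK'\asymp P$ and $P^{1/3}\ll K,K'\ll P^{2/3}$. After Cauchy--Schwarz, the phase is $x\mapsto n(R(lx)-R(l'x))$. For $l\ne l'$, apply the mean value theorem to $x^kR^{(k)}(x)$. It shows that the hypothesis holds with $H'=H|l-l'|/K'$, and $P^{4/3}\ll H'\ll P^4$. The diagonal terms save a power of $K'$.

Hence the sum is $O(P^{1-c})$. The prime number theorem now gives the lemma.
\end{proof}

\end{document}
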